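\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\let\kappa=\varkappa
\let\epsilon=\varepsilon
\let\phi=\varphi
\let\p\partial

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\HH{\mathsf{H}}
\def\XX{\mathcal X}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cI{\mathcal I}
\def\cK{\mathcal K}
\def\wt{\widetilde}
\def\wh{\widehat}
\def\id{\mathrm{id}}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Wave fronts in a ball and pinching below one quarter}
\author{Claude}
\date{Autonomous unpublished manuscript}

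\begin{abstract}
A Bott--Samelson theorem is proved for wave fronts that reconverge
into a ball instead of a point. It is used to show that a closed
simply connected manifold of any even dimension with sectional
curvature between $1$ and $4.03$ has the integral cohomology ring
of a compact rank one symmetric space. The same is shown for the
universal cover of a Cauchy surface in any refocusing globally
hyperbolic spacetime.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Bott--Samelson theorems in contact geometry}
Let $M$ be a connected manifold without boundary of dimension $n\ge 2$,
and let $\alpha$ be a contact form for the standard co-oriented contact
structure on its spherical cotangent bundle $ST^*M$. A Legendrian isotopy
$\{L_t\}_{t\in[0,1]}$ is {\it non-negative\/} if $\alpha$ takes
non-negative values on the velocities of its points. Positive and
non-positive isotopies are defined likewise. The {\it wave front\/}
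of a Legendrian submanifold is its projection to~$M$, and a {\it ball\/}
in $M$ is an open subset diffeomorphic to~$\R^n$.

Let us say that $M$ is of {\it rank one type\/} if it is closed,
$\pi_1(M)$ is finite, and the universal cover of $M$ has the integral
cohomology ring of a compact rank one symmetric space (CROSS).
The theorems of Bott, Samelson and B\'erard-Bergery derive conclusions
of this kind from the simultaneous return of all geodesics issuing
from a point, see~\cite[Ch.~7]{Bes}. In contact terms, a positive
isotopy from a fibre of $ST^*M$ to a fibre forces $M$ to be of rank
one type. This is due to Chernov and Nemirovski~\cite{ChNe1} for
compactness and the fundamental group and to Frauenfelder, Labrousse
and Schlenk~\cite{FLS} for cohomology, see also~\cite{Da}.
The following theorem requires only that the final wave front should
fit into a ball. The ball may be large and the front may be
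arbitrarily complicated.

\begin{thm}
\label{Ball}
Let $\{L_t\}_{t\in[0,1]}$ be a non-negative or non-positive Legendrian
isotopy with $L_0=ST^*_yM$. If the wave front of $L_1$ lies in a ball
that does not contain~$y$, then $M$ is of rank one type.
\end{thm}

The proof, given in \S\S\ref{Fronts}--\ref{Loops}, starts from the idea
behind the non-displacement theorem of Chernov and
Nemirovski~\cite[Theorem~2.5]{ChNe2}. If a Legendrian submanifold
avoids a suitable set, then its generating hypersurface is a fibre
bundle by Ehresmann's theorem, and the homotopy lifting property can be
played against the known topology of that hypersurface.

\begin{cor}
\label{Riem}
Let $M$ be a complete Riemannian manifold. Suppose that all geodesics
of length $\ell$ issuing from $x\in M$ end in a ball $B$ and that there
is a point $y\notin B$ with $\dist(x,y)\le\ell$. Then $M$ is of rank
one type.
\end{cor}

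\begin{proof}
Take the contact form defined by the metric. Its Reeb flow $g_t$ is
the co-geodesic flow. Let $c:[0,1]\to M$ be a path from $y$ to $x$
with $|\dot c|\le\ell$. The values of $\alpha$ on the velocities of
the isotopy $L_t=g_{t\ell}(ST^*_{c(t)}M)$ are at least
$\ell-|\dot c|\ge 0$, so Theorem~\ref{Ball} applies.
\end{proof}

\subsection{Pinching and wave fronts}
Let $M$ be a closed simply connected Riemannian manifold with sectional
curvature $1\le K\le\Lambda$. If $\Lambda=4$, then $M$ is homeomorphic
to a CROSS by the theorems of Berger and Klingenberg, see~\cite{ChEb}.
Berger~\cite{Be} extended this to $\Lambda=4+\epsilon(n)$, and
Petersen and Tao~\cite{PeTa} obtained a diffeomorphism. Both proofs are
by compactness and give no control of $\epsilon(n)$ as $n\to\infty$.

The problem of going beyond $4$ {\it uniformly in the dimension\/}
was taken up by Abresch and Meyer~\cite{AbMe1,AbMe2}. For odd $n$ and
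$\Lambda=4(1+10^{-6})^2$, they showed that $M$ is homeomorphic to the
sphere. In even dimensions, where the projective spaces occur, their
result is partial. For
$$
\Lambda=4\left(1+\tfrac{1}{27000}\right)^2=4.00029\ldots,
$$
the cohomology rings of $M$ with coefficients in $\Q$ and $\Z/2$ are
those of a CROSS or truncated polynomial rings on a generator of
degree~$8$. This excludes neither odd torsion nor analogues of the
Cayley plane in higher dimensions. The next theorem settles the
cohomological form of the problem and makes the admissible excess
over $4$ a hundred times larger.

\begin{thm}
\label{Pinch}
A closed simply connected Riemannian manifold of even dimension with
$1\le K\le 4.03$ has the integral cohomology ring of a CROSS.
\end{thm}

\begin{proof}
Set $r=\pi/\sqrt{4.03}$. Klingenberg's estimate for even dimensions
gives $\inj M\ge r$, see~\cite[Ch.~5]{ChEb}. If $\diam M>\pi/2$, then
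$M$ is homeomorphic to the sphere by the theorem of Grove and
Shiohama~\cite{GrSh}. Otherwise, the horseshoe inequality proved in
Theorem~\ref{Horseshoe} shows that all geodesics of length $\pi$ issuing
from a point $x$ end in the ball $\{\dist(x,\cdot)<r\}$. Apply
Corollary~\ref{Riem} with any point $y$ at distance $r$ from~$x$.
\end{proof}

In particular, if $n\equiv 2\pmod 4$, then $M$ is homotopy equivalent
to $S^n$ or $\mathbb{CP}^{n/2}$. Together with the odd-dimensional result
of~\cite{AbMe1}, the theorem provides one constant $\Lambda>4$ that forces
the integral cohomology ring of a CROSS in all dimensions.
The method does not determine the diffeomorphism type, and $4.03$
is not claimed to be optimal.

\subsection{Refocusing and causality}
Let $\XX$ be a globally hyperbolic spacetime of dimension at least three.
Following Low~\cite{Lo}, call $\XX$ {\it refocusing\/} if there is a
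point $p\in\XX$ such that for every sufficiently small neighbourhood
$V\ni p$ one can find $q\notin V$ with all light rays through $q$
entering~$V$. This is the obstruction to recovering the topology of
$\XX$ from its skies by Low's procedure, see~\cite[\S 1]{Ba}.

The Cauchy surface of a refocusing spacetime is compact~\cite{Lo} and
has finite fundamental group~\cite{ChRu}. Bauermeister~\cite{Ba} recently
showed that refocusing does not imply the existence of two points
with the same sky. He also proved that the Cauchy surface is of rank
one type if the skies of the points $q$ converge to the sky of $p$ in
the $C^\infty$-topology. This extra assumption can now be removed.

\begin{thm}
\label{Refocus}
A smooth spacelike Cauchy surface of a refocusing globally hyperbolic
spacetime is of rank one type.
\end{thm}

\begin{proof}
All such surfaces are diffeomorphic, and we may choose one, $M$, passing
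through~$p$, see~\cite{BeSa}. For a ball $B\subset M$ around $p$, let $V$
be its Cauchy development, i.e.\ the open set of points such that all
endless causal curves through them meet~$B$. The set $V$ shrinks to $p$
together with~$B$. (Otherwise its points on a small sphere around $p$
would accumulate at a point $p'\ne p$ causally related to~$p$.
The non-empty open subset of $M$ timelike related to $p'$ would then
lie in every~$B$.)

Hence, for small $B$ there is a point $q\notin V$ such that all light
rays through $q$ meet~$B$. This means that the sky of $q$, viewed as
a Legendrian sphere in $ST^*M$, has its wave front in~$B$.
Since $q\notin V$, it is causally related to a point $y\in M-B$, whose
sky is $ST^*_yM$. The skies of causally related points are joined by a
non-negative Legendrian isotopy~\cite[Proposition~1.2]{ChNe2},
so Theorem~\ref{Ball} applies.
\end{proof}

Similarly, Corollary~\ref{Riem} shows that the $\wt Y^x$-manifolds
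of Chernov, Kinlaw and Sadykov~\cite{CKS} are of rank one type.
Compactness and the finiteness of $\pi_1$ were proved there,
and the statement about cohomology was obtained for $n\le 3$.

\subsection*{Acknowledgments}
Besides~\cite{ChNe2}, this paper borrows from the following sources.
The monotonicity of generating families along positive isotopies is
familiar from~\cite{CFP}. McCleary's theorem is used as in~\cite{FLS}.
The operation in \S\ref{Intersect} is a form of Turaev's homotopy
intersection pairing, cf.~\cite{MaTu}. The horseshoe inequality was
conjectured by Berger and first proved, with the smaller constant
quoted above, in~\cite{AbMe1}. The idea of studying a horseshoe
from its midpoint is taken from there.

\section{A finiteness result for wave fronts}
\label{Fronts}

\subsection{Generating hypersurfaces (after Eliashberg and Gromov)}
In this section $M$ is closed. Consider a function $f=f(x,\xi)$ on
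$M\times\R^N$ that equals a non-degenerate quadratic form $Q(\xi)$
outside a compact set. Assume that zero is a regular value both of $f$
and of $(f,d_\xi f)$. The hypersurface $\{f=0\}$ {\it generates\/}
a Legendrian submanifold $L\subset ST^*M$ if the map
$$
\Sigma_f:=\{f=0,\ d_\xi f=0\}\ni(x,\xi)\longmapsto [d_xf(x,\xi)]\in ST^*_xM
$$
is a diffeomorphism onto~$L$. The wave front of $L$ is then the
projection of $\Sigma_f$ to~$M$.

For $N=0$, one obtains the Legendrian lift $L_f$ of the co-oriented
hypersurface $\{f=0\}\subset M$. The same submanifold is generated by the
{\it stabilisation\/} $\phi(\xi)f(x)+Q(\xi)$. Here $\phi$ is a cut-off
function with $\|d\phi\|\le1$ that equals $1$ on a ball so large that
the $\xi$-derivative of the stabilisation vanishes only at $\xi=0$.

The following result is due to Eliashberg and
Gromov~\cite[Theorem~4.2.1]{ElGr}, with a correction by Pushkar'.
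We use it in the form given in~\cite[Theorem~2.2]{ChNe2}.

\begin{thm}
\label{Gen}
Let $\{L_t\}_{t\in[0,1]}$ be a Legendrian isotopy starting at $L_f$,
where $f:M\to\R$. Then the $L_t$ are generated by the zero sets of
a smooth family of functions $f_t:M\times\R^N\to\R$ such that $f_0$ is
a stabilisation of $f$ and all $f_t$ equal $Q$ outside a compact set.
\end{thm}

\begin{lem}
\label{Monotone}
If the isotopy is positive, the family can be chosen so that the domains
$W_t=\{f_t\le0\}$ increase with~$t$. The inclusion $W_0\subset W_1$
is then a homotopy equivalence.
\end{lem}

\begin{proof}
Differentiating $f_t(x_t,\xi_t)=0$ along a path
$(x_t,\xi_t)\in\Sigma_{f_t}$ gives $\p_tf_t=-d_xf_t(\dot x_t)$, which is
negative because the isotopy is positive. Hence, the closed subsets
$$
\{d_\xi f_t=0\}\quad\mbox{ and }\quad\{f_t=0,\ \p_tf_t\ge0\}
$$
of $[0,1]\times M\times\R^N$ are disjoint. Let $\beta$ be a smooth
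function with values in $[0,1]$ that vanishes near the first set
and equals $1$ on the second. The time-dependent vector field
$$
Z_t=-\beta\,\p_tf_t\,\frac{\nabla_\xi f_t}{|\nabla_\xi f_t|^2}
$$
is compactly supported and tangent to the fibres of $M\times\R^N\to M$.
On $\{f_t=0\}$ we have $\p_tf_t+Z_tf_t=(1-\beta)\p_tf_t\le0$.
Its flow $\Psi_t$ therefore satisfies $\Psi_t\Psi_s^{-1}(W_s)\subset W_t$
for $s\le t$. The functions $f_t\circ\Psi_t$ generate the same Legendrian
submanifolds and have increasing sublevel sets.

Since zero is a regular value of each $f_t$, there is an ambient isotopy
$\Phi_t$ with $\Phi_t(W_0)=W_t$. The maps $\Phi_t^{-1}|_{W_0}$ form
a homotopy from $\id_{W_0}$ to the composition of the inclusion
$W_0\subset W_1$ with the diffeomorphism $\Phi_1^{-1}:W_1\to W_0$.
This proves the second claim.
\end{proof}

\subsection{Loops in the complement of a wave front}
From now on, homology is taken with coefficients in a field~$\Bbbk$,
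and $\Omega$ denotes the based loop space.

\begin{thm}
\label{Finite}
Let $\{L_t\}_{t\in[0,1]}$ be a non-negative Legendrian isotopy with
$L_0=ST^*_yM$, and let $U\ni y$ be an open set whose closure is disjoint
from the wave front of~$L_1$. Then the image of
$$
\HH_*(\Omega U)\longrightarrow\HH_*(\Omega M),
$$
where the loops are based at $y$, has finite total dimension.
\end{thm}

\begin{proof}
Fix a Riemannian metric with co-geodesic flow $g_t$ and replace $L_t$
by $g_{\epsilon(1+t)}(L_t)$ for a small $\epsilon>0$. The new isotopy
is positive and its final front still misses~$U$. It starts at $L_f$,
where $f$ equals $\dist(y,\cdot)^2-\epsilon^2$ on the closed
$\epsilon$-ball around $y$ and is positive elsewhere.
Choose $f_t$ and $W_t$ as in Lemma~\ref{Monotone}. For a large constant
$C$, the set
$$
E:=\{f_t\le -C\}=M\times\{Q\le -C\}
$$
is independent of $t$ and lies in the region where $f_t=Q$.

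The only critical point of $f_0$ in $W_0$ is $(y,0)$. It is non-degenerate
and its index $\nu$ is the index of~$Q$. Its descending disc $e$ for
the product metric lies in the fibre $\{y\}\times\R^N$. By Morse theory
and Lemma~\ref{Monotone}, both inclusions
$$
E\cup e\subset W_0\subset W_1
$$
are homotopy equivalences.

For $X\subset M\times\R^N$, let $\wh X$ be the space of pairs
$(w,\gamma)$, where $w\in X$ and $\gamma$ is a path in $M$ from the
projection of $w$ to~$y$. It is a fibration over $X$ with fibre~$\Omega M$.
The above homotopy equivalences and excision show that the inclusion
$$
j:(e,\p e)\times\Omega M\longrightarrow(\wh W_1,\wh E)
$$
induces an isomorphism $\HH_{*-\nu}(\Omega M)\cong\HH_*(\wh W_1,\wh E)$.

On the other hand, the hypersurface $\{f_1=0\}$ is transverse to the
fibres $\{x\}\times\R^N$ for all $x\in U$ and is standard at infinity.
By Ehresmann's theorem, the part of $(W_1,E)$ over $U$ is a locally trivial
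bundle of pairs. Let $(F,F')$ be its fibre over~$y$. This is a pair of
sublevel sets of a function on $\R^N$ that equals $Q$ at infinity,
so $\HH_*(F,F')$ is finite dimensional.

The pull-back of this bundle to $\Omega U\times[0,1]$ by the evaluation
map is trivial. Hence, there are maps of pairs
$$
\tau_{\gamma,t}:(F,F')\longrightarrow(W_1,E),\qquad
\gamma\in\Omega U,\ t\in[0,1],
$$
depending continuously on $(\gamma,t)$, such that $\tau_{\gamma,0}$ is
the inclusion and $\tau_{\gamma,t}$ takes values in the fibre
over~$\gamma(t)$. The formula
$$
(w,\gamma)\longmapsto\bigl(\tau_{\gamma,t}(w),\gamma|_{[t,1]}\bigr)
$$
deforms the restriction of $j$ to $(e,\p e)\times\Omega U$ into a map
with values in $(F,F')\times\{\mbox{constant path}\}$. Thus,
$\HH_*(\Omega U)\to\HH_*(\Omega M)$ factors through $\HH_{*+\nu}(F,F')$.
\end{proof}

\begin{rem}
In the situation of Corollary~\ref{Riem}, one may think of $W_1$ as the
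contractible space of paths of length at most $\ell$ starting at~$x$.
No geodesic of length $\ell$ from $x$ ends in $U$, so the endpoint map
behaves over $U$ as a fibration with the homology of its fibre finite
dimensional. Dragging the endpoint along a family of loops in $U$ then
deforms that family into one of bounded length in~$M$.
\end{rem}

\section{Loops on a punctured manifold}
\label{Loops}

\subsection{Intersecting loops}
\label{Intersect}
In this subsection and the next, $M$ is closed and simply connected,
$n\ge3$, and $U$ is the complement of a point in~$M$. Choose coordinates
centred at that point. Let $S\subset U$ be the unit sphere in these
coordinates and take a base point $x\in S$. We use Moore paths, so that
concatenation is associative. The Pontryagin algebras
$$
\cA=\HH_*(\Omega U)\quad\mbox{ and }\quad\cB=\HH_*(\Omega M)
$$
are connected cocommutative graded Hopf algebras, finite dimensional
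in each degree. The superscript ${}^+$ will denote the part of positive
degree. Let $\cI\subset\cB$ be the image and $\cK\subset\cA$ the kernel
of the homomorphism $i:\cA\to\cB$ induced by the inclusion.

The sphere $S$ defines a map $S^{n-2}\to\Omega U$ and hence a primitive
class $\omega\in\cA_{n-2}$. It belongs to $\cK$ because $S$ bounds a
ball in~$M$.

\begin{lem}
\label{Eta}
For every homogeneous $a\in\cA^+$ there is a linear map
$\eta_a:\cA^+\to\cA$ such that $\eta_a(\omega)=a$ and
$\eta_a(uv)=u\,\eta_a(v)$ for all $u\in\cA$, $v\in\cA^+$.
\end{lem}

\begin{proof}
Let $X$ be the complement of the open unit ball in~$M$. Let $Y$ be the
union of the complement of the open ball of radius $2$ with a radial
segment that runs inwards from it, crosses $S$ at a point $z\ne x$,
and ends at a point $x'$ of norm~$1/2$. The inclusions of $X$ and $Y$
into $U$ are homotopy equivalences, $x\notin Y$, and $x'\notin X$.

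Let $P\to U$ be the fibration of paths in $U$ starting at $x$, and
$P'\to U$ the fibration of paths in $U$ ending at~$x'$. Subscripts will
denote restrictions. Since $U$ is simply connected, the homology of the
space of paths between any two of its points is canonically~$\cA$.
The spaces $P_X$ and $P'_Y$ are weakly contractible, so the boundary
maps are isomorphisms
$$
\HH_{*+1}(P_X,P_x)\cong\cA^+\quad\mbox{ and }\quad
\HH_{*+1}(P'_Y,P'_{x'})\cong\cA^+ .
$$
Regard $v\in\cA^+$ as an element of the first group and $a$ as an element
of the second. The set $(\{x\}\times Y)\cup(X\times\{x'\})$ is disjoint
from the diagonal $\Delta\subset U\times U$. We can therefore define
$\eta_a(v)$ as the image of $v\times a$ under
$$
\HH_*\bigl(P\times P',(P\times P')_{U\times U-\Delta}\bigr)
\overset{\cong}{\longrightarrow}
\HH_{*-n}\bigl((P\times P')_\Delta\bigr)\longrightarrow\cA .
$$
The first arrow is the Thom isomorphism, given by the cap product with
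the pull-back of the Thom class of~$\Delta$. The second is induced by
concatenation of paths.

The left action of $\Omega U$ on $P$ preserves the fibres and commutes
with concatenation. Hence, $\eta_a$ is $\cA$-linear up to the usual sign,
which is removed by multiplying $\eta_a(v)$ by a sign depending
on~$\deg v$.

The class $\omega$ is represented by a map
$(D^{n-1},S^{n-2})\to(P_S,P_x)$ covering a map of degree one onto~$S$.
The sphere $S$ meets $Y$ transversally at the single point~$z$.
By excision, $\eta_a(\omega)$ is, up to sign, the product of the images
of $\omega$ and $a$ in
$$
\HH_*(P_S,P_{S-z})\cong\HH_{*-n+1}(P_z)\quad\mbox{ and }\quad
\HH_*(P'_Y,P'_{Y-z})\cong\HH_{*-1}(P'_z).
$$
The first image is the class of a point. The second is computed by
taking the boundary over the component of $Y-z$ containing~$x'$,
so it equals $\pm a$. Thus, $\eta_a(\omega)=\pm a$, and we change
the sign of $\eta_a$ if necessary.
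\end{proof}

\subsection{A gap in loop space homology}
Assume now that $\cI$ is finite dimensional and let $m$ be its top degree.
A finite dimensional connected graded Hopf algebra is a Poincar\'e
algebra, see~\cite[Ch.~12]{Mar}. In particular,
\begin{equation}
\label{Socle}
\dim\cI_m=1\quad\mbox{ and }\quad\{g\in\cI\mid g\,\cI^+=0\}=\cI_m .
\end{equation}
Choose a graded linear section $g\mapsto\wt g$ of $i:\cA\to\cI$, and let
$$
\omega^g:=\sum\pm\,\wt g'\,\omega\,\chi(\wt g'')\in\cK
$$
be the result of the adjoint action of $\wt g$ on~$\omega$. Here
$\sum\wt g'\otimes\wt g''$ is the coproduct of $\wt g$ and $\chi$ is
the antipode. The class $\omega^g$ is primitive because $\cA$ is
cocommutative. It is the sum of $\wt g\omega$ and terms of the form
$u\omega v$ with $v\in\cA^+$. Hence, by Lemma~\ref{Eta},
\begin{equation}
\label{EtaOmega}
\eta_a(\omega^g)\equiv\wt g\,a\pmod{\cK}.
\end{equation}

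\begin{lem}
\label{Words}
For every $s\ge0$, the map
$$
\mu_s:(\cI_{<m})^{\otimes s}\otimes\cI\longrightarrow\cK^s/\cK^{s+1},
\qquad
g_1\otimes\dots\otimes g_s\otimes g\longmapsto
\omega^{g_1}\cdots\omega^{g_s}\,\wt g,
$$
is injective. Here $\cK^s$ is the power of the ideal $\cK$, and
$\cK^0=\cA$.
\end{lem}

\begin{proof}
The case $s=0$ is trivial, and we proceed by induction.
For a tensor $T$ over $\cI_{<m}$, let $w(T)$ be the corresponding
combination of products of the classes~$\omega^g$. Suppose that
$$
\sum\nolimits_j w(T_j)\,\wt e_j\in\cK^{s+1},
$$
where $\{e_j\}$ is a homogeneous basis of $\cI$ and the tensors
$T_j\in(\cI_{<m})^{\otimes s}$ are not all zero. Let $e_1$ have the
largest degree among the $e_j$ with $T_j\ne0$.

Let $\rho:\cA\to\cA\otimes\cI$ be the coproduct followed by
$\id\otimes i$. It is a homomorphism of algebras that takes $\cK$ into
$\cK\otimes\cI$ and hence $\cK^{s+1}$ into $\cK^{s+1}\otimes\cI$.
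Furthermore, $\rho(\omega^g)=\omega^g\otimes1$, and $\rho(\wt e_j)$ is
the sum of $1\otimes e_j$ and terms whose second factor has smaller degree.
Applying $\rho$ to our relation and taking the coefficient of $e_1$
in the second factor, we find that $w(T_1)\in\cK^{s+1}$.

Write $T_1=\sum_l T'_l\otimes g_l$ with linearly independent
$T'_l\in(\cI_{<m})^{\otimes(s-1)}$ and with $g_l\in\cI_{<m}$.
For a homogeneous $g\in\cI^+$, the map $\eta_{\wt g}$ takes $\cK^{s+1}$
into $\cK^s$ by $\cA$-linearity. It follows from~\eqref{EtaOmega} that
$$
\mu_{s-1}\Bigl(\sum\nolimits_l T'_l\otimes g_l\,g\Bigr)=0 .
$$
By the induction hypothesis, $g_l\,\cI^+=0$ for all~$l$. So $g_l=0$
by~\eqref{Socle}, which contradicts $T_1\ne0$.
\end{proof}

\begin{prop}
\label{Gap}
If $\cI$ is finite dimensional with top degree $m$, then
$\cB_j=\cI_j$ for all $j\le m+n-2$.
\end{prop}

\begin{proof}
Let $A$, $B$, and $I$ be the Poincar\'e series of $\cA$, $\cB$, and $\cI$
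in the variable~$t$. Inequalities between series will be understood
coefficientwise. By Lemma~\ref{Words},
\begin{equation}
\label{Lower}
A\ge\frac{I}{1-t^{n-2}(I-t^m)}\equiv\frac{I}{1-t^{n-2}I}
\pmod{t^{m+n-2}}.
\end{equation}

Let $G$ be the restriction to $U$ of the path fibration of~$M$, that is,
the homotopy fibre of the inclusion $U\subset M$. The total space of the
path fibration is contractible, so excision gives
$\wt\HH_j(G)\cong\cB_{j-n+1}$. There is a homotopy fibration
$\Omega U\to\Omega M\to G$, induced from the path fibration of the simply
connected space~$U$. Its relative Serre spectral sequence starts from
$\wt\HH_*(G)\otimes\cA$ and converges to $\HH_*(\Omega M,\Omega U)$.
The dimension of the latter in degree $j$ is
$\dim\cK_{j-1}+\dim(\cB/\cI)_j$. Hence,
$$
(A-I)+t^{-1}(B-I)\le t^{n-2}BA .
$$
Suppose that the lowest term of $B-I$ is $ct^d$ with $c>0$ and
$d\le m+n-2$. Modulo $t^d$, the last inequality reads
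$A(1-t^{n-2}I)\le I-ct^{d-1}$. The series $(1-t^{n-2}I)^{-1}$ has
non-negative coefficients, and multiplying by it we get
$$
A\le\frac{I}{1-t^{n-2}I}-ct^{d-1}\pmod{t^d}.
$$
This contradicts~\eqref{Lower} in degree $d-1$.
\end{proof}

\begin{cor}
\label{Periodic}
If $\cI$ is finite dimensional, then the Betti numbers of $\Omega M$
over $\Bbbk$ form a periodic sequence.
\end{cor}

\begin{proof}
Set $q=m+n-1$. By Proposition~\ref{Gap} and~\eqref{Socle}, we have
$\dim\cB_m=1$ and $\cB_j=0$ for $m<j<q$.

Let $C$ be an Adams--Hilton model of $M$. This is a chain algebra with
$C_0=\Bbbk$, $\HH_*(C)=\cB$, and $\Tor^C(\Bbbk,\Bbbk)=\HH_*(M)$.
(See~\cite{FHT} for this and for semifree resolutions.)
The differential ideal $Z=C_{>m}\oplus\p C_{m+1}$ has homology $\cB_{>m}$,
and the quotient $V=C/Z$ has homology~$\cB_{\le m}$. Filtering $V$ by
similar truncations gives a spectral sequence
$$
\HH_*(M)\otimes\cB_{\le m}\Longrightarrow\Tor^C(\Bbbk,V).
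$$
So $\Tor^C(\Bbbk,V)$ is one-dimensional in degree $m+n$ and vanishes
in higher degrees. By the exact sequence of $Z\to C\to V$, the space
$\Tor^C(\Bbbk,Z)$ is one-dimensional in degree $q$ and vanishes in higher
degrees. It vanishes in lower degrees because $\HH_*(Z)$ does.

Thus, the minimal semifree resolution of $Z$ has a single generator,
of degree~$q$. In other words, $Z$ is quasi-isomorphic to $C$ shifted
by~$q$, and $\cB_{j+q}\cong\cB_j$ for all $j\ge0$.
\end{proof}

\begin{rem}
For $\Bbbk=\Q$, the corollary also follows from the theorem of Halperin
and Lemaire~\cite{HaLe} that $i$ is onto unless $\HH^*(M;\Q)$ is generated
by one element; see also~\cite{FeTa}. The case needed below is that of
finite fields.
\end{rem}

\subsection{Proof of Theorem~\ref{Ball}}
The fibrewise antipodal map of $ST^*M$ preserves fibres and wave fronts
and reverses the co-orientation. We may therefore assume that the isotopy
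is non-negative. Choose a smoothly embedded closed disc $D\not\ni y$
of dimension $n$ containing the front of $L_1$ in its interior.

Suppose first that $M$ is closed. The degree zero part of
Theorem~\ref{Finite} for $U=M-D$ says that $\pi_1(M-D)\to\pi_1(M)$ has
finite image. This map is onto, so $\pi_1(M)$ is finite.

If $M$ were not closed, we could take a compact connected domain containing
$D$ and all the fronts in its interior, double it, and form the connected
sum with an $n$-torus in the second half. The hypotheses would then hold
on a closed manifold with infinite fundamental group, which has just been
excluded.

Now lift the isotopy to the universal cover. The final front is connected
and hence lies in a single lift of~$D$. So we may assume that $M$ is closed
and simply connected, and also that $n\ge3$, since otherwise $M=S^2$.
The inclusion of $M-D$ into the complement of the centre of $D$ is a
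homotopy equivalence. By Theorem~\ref{Finite} and Corollary~\ref{Periodic},
the Betti numbers of $\Omega M$ over $\Z/p$ are bounded for every prime~$p$.

McCleary's theorem~\cite{Mc} states that the mod $p$ Betti numbers of the
loop space of a simply connected finite complex are unbounded if its
mod $p$ cohomology algebra requires at least two generators. Hence,
$\HH^*(M;\Z/p)$ is generated by one element for every~$p$.
This element has degree at least two, so no two consecutive mod $p$ Betti
numbers of $M$ are non-zero, and $\HH^*(M;\Z)$ has no torsion. A generator
$u$ of the lowest non-zero group of positive degree then generates the
cohomology algebra modulo every prime. Therefore
$$
\HH^*(M;\Z)=\Z[u]/(u^{k+1})
$$
for some $k\ge1$. If $k=2$, then $\deg u\in\{2,4,8\}$ by Adams'
theorem~\cite{Ad}. If $k\ge3$, then $\deg u\in\{2,4\}$
by~\cite[Corollary~4L.10]{Ha}. Each of these rings is the cohomology ring
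of a CROSS.
\qed

\section{The horseshoe inequality}

\subsection{Statement and comparison estimates}
Throughout this section, $\kappa=\sqrt{4.03}$ and
$r=\pi/\kappa=1.564938\ldots$ Note that
\begin{equation}
\label{Numbers}
\cos r<\tfrac{\pi}{2}-r<0.00586,\qquad \tfrac r2<0.7825,\qquad
\sin\tfrac r2>0.705 .
\end{equation}

\begin{thm}
\label{Horseshoe}
Let $M$ be a closed Riemannian manifold with $1\le K\le\kappa^2$ and
$r\le\inj M\le\diam M\le\pi/2$. Then every unit speed geodesic $\gamma$
satisfies
$$
\dist\bigl(\gamma(-\tfrac\pi2),\gamma(\tfrac\pi2)\bigr)<r .
$$
\end{thm}

We keep these hypotheses and the geodesic $\gamma$ until the end of the
paper. In place of the mixed Jacobi field estimates of~\cite{AbMe1},
the proof uses one second variation and a maximum principle.

Let $\zeta$ be a unit speed geodesic and $z$ a point at distance $\rho$
from~$\zeta(0)$. Suppose that a minimal geodesic from $\zeta(0)$ to $z$
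makes the angle $\theta$ with $\dot\zeta(0)$. Toponogov's hinge
theorem~\cite[Ch.~2]{ChEb} gives
\begin{equation}
\label{Hinge}
\cos\dist(z,\zeta(t))\ge\cos\rho\cos t+\sin\rho\cos\theta\sin t,
\qquad|t|\le\pi .
\end{equation}
Applying this in both directions from an interior point of a segment
and eliminating $\theta$, we obtain the following property:
\begin{itemize}
\item[($*$)] if $\cos\dist(z,\cdot)\le\delta$ at both ends of a geodesic
segment of length $2\lambda<\pi$, where $\delta\ge0$, then
$\cos\dist(z,\cdot)\le\delta/\cos\lambda$ on the whole segment.
\end{itemize}

From now on, let $\rho=\dist(\gamma(0),\cdot)$ and $h=\cos\rho$.
The function $h$ is smooth on $\{\rho<r\}$. By the Hessian comparison
theorem, the symmetric operator $\mathsf S:=\Hess h+h\cdot\id$ satisfies
$$
0\le\mathsf S\le\sin\rho\,(\cot\rho-\kappa\cot\kappa\rho)
$$
there. We have
$$
\cot\rho-\kappa\cot\kappa\rho=\sum_{j\ge1}c_j(\kappa^{2j}-1)\rho^{2j-1},
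\qquad
\tan\rho=\sum_{j\ge1}c_j(4^j-1)\rho^{2j-1}
$$
with the same $c_j>0$. The ratio of the coefficients increases with $j$,
so the ratio of the two functions increases with~$\rho$. At $\rho=1.184$
their values are $2.4995\ldots$ and $2.4551\ldots$, and the ratio is less
than $1.02$. Since $\cos1.184<0.378$, it follows that
\begin{equation}
\label{HessBound}
0\le\mathsf S\le1.02\,(h^{-1}-h)\quad\mbox{ on the set }\{h\ge0.378\}.
\end{equation}

\subsection{Second variation of a chord}
Let $r/2\le s\le0.99$ and let $P:[0,d]\to M$ be a unit speed minimal
geodesic from $\gamma(-s)$ to $\gamma(s)$. Set
$$
a_1=\langle\dot\gamma(-s),\dot P(0)\rangle,\quad
a_2=\langle\dot\gamma(s),\dot P(d)\rangle,\quad
b=(a_1+a_2)\sin s,\quad c=\cos s .
$$
Call a smooth variation $P_\tau$ of $P$ {\it admissible\/} if the endpoints
of $P_\tau$ are $\gamma(\mp(s+\tau\sin s))$. The length $\ell(\tau)$ of
an admissible variation has $\ell'(0)=b$.

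\begin{lem}
\label{Second}
If $d\ge1.55$ and $b\ge-0.028$, then there is an admissible variation with
$$
\ell''(0)\le0.032-1.51\,c^2+(3.02\,c-1.02\,c^{-1})\,b+1.4\,c\,|b|+4.9\,b^2 .
$$
\end{lem}

\begin{proof}
Write $h(t)$ for $h(P(t))$. Then $h(0)=h(d)=c$, $\dot h(0)=a_1\sin s$,
and $\dot h(d)=-a_2\sin s$. Apply~\eqref{Hinge} at the two ends of $P$
with $z=\gamma(0)$, and add the results with the weights $\sin(d-t)$
and $\sin t$. This gives
$$
h(t)\bigl(\sin t+\sin(d-t)\bigr)\ge c\sin d+b\sin t\sin(d-t).
$$
As $d\le\pi/2$ and $c\ge\cos0.99>0.5486$, we deduce that
$$
h(t)\ge c\cos\tfrac d2-0.014\sin\tfrac d2\ge\frac{c-0.014}{\sqrt2}>0.378 .
$$
Hence, \eqref{HessBound} holds along $P$, and $h^{-2}<7$ there.

The variation $P_\tau(t)=\exp_{P(t)}(-\tau\nabla h)$ is admissible and its
transversal curves are geodesics. Let $X$ be the component of $-\nabla h$
normal to~$P$. Then $|X|^2=1-h^2-\dot h^2$, and the covariant derivative
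$\dot X$ is the normal component of $-\mathsf S\dot P$. Since
$\langle\mathsf S\dot P,\dot P\rangle=\ddot h+h$,
inequality~\eqref{HessBound} yields
$$
|\dot X|^2\le1.02\,(h^{-1}-h)(\ddot h+h)-(\ddot h+h)^2 .
$$
The second variation formula and $K\ge1$ give
$\ell''(0)\le\int(|\dot X|^2-|X|^2)$, with all integrals taken over $[0,d]$.
Integration by parts shows that
\begin{align*}
\int(h^{-1}-h)(\ddot h+h)&=\int(1-h^2)+\int(1+h^{-2})\dot h^2-(c^{-1}-c)\,b,\\
\int(\ddot h+h)^2&=\int(\ddot h^2-2\dot h^2+h^2)-2cb .
\end{align*}
Therefore, in terms of $L^2$-norms,
\begin{equation}
\label{Index}
\ell''(0)\le0.02\,d-1.02\,\|h\|^2+(3.02\,c-1.02\,c^{-1})\,b
+11.16\,\|\dot h\|^2-\|\ddot h\|^2 .
\end{equation}

We have $h^2\ge c^2+2c(h-c)$ and
$$
\int(h-c)=\int(\tfrac d2-t)\,\dot h\ge-\sqrt{d^3/12}\;\|\dot h\| .
$$
Since $1.55\le d\le\pi/2$, the first two terms on the right
of~\eqref{Index} add up to at most $0.032-1.58\,c^2+1.16\,c\,\|\dot h\|$.

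Finally, write $\dot h=b\,(\frac12-\frac td)+v$. The function $v$ has mean
zero and $v(0)=v(d)$. By Wirtinger's inequality,
$$
\|\ddot h\|^2=b^2/d+\|\dot v\|^2\ge(2\pi/d)^2\|v\|^2\ge16\,\|v\|^2 .
$$
Also $\|\dot h\|\le\beta+\|v\|$, where $\beta=0.362\,|b|$.
Maximising over $\|v\|$, we get
\begin{align*}
1.16\,c\,\|\dot h\|+11.16\,\|\dot h\|^2-\|\ddot h\|^2
&\le1.16\,c\beta+11.16\,\beta^2+\frac{(1.16\,c+22.32\,\beta)^2}{19.36}\\
&\le0.07\,c^2+1.4\,c\,|b|+4.9\,b^2 .
\end{align*}
Substituting these bounds into~\eqref{Index} proves the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{Horseshoe}}
Assume that $\dist(\gamma(-\frac\pi2),\gamma(\frac\pi2))\ge r$, and consider
$$
d(s):=\dist(\gamma(-s),\gamma(s)),\qquad r/2\le s\le0.99 .
$$
Every segment of $\gamma$ of length $r$ is minimal. Apply ($*$) to the
point $\gamma(\frac\pi2)$ and the segment
$\gamma([-\frac\pi2,\frac\pi2-r])$, and then to the symmetric configuration.
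By~\eqref{Numbers}, we obtain
\begin{equation}
\label{Shell}
\cos\dist\bigl(\gamma(\mp s),\gamma(\pm\tfrac\pi2)\bigr)
\le\frac{\cos r}{\sin(r/2)}<0.0084 .
\end{equation}
Another application of ($*$), to the point $\gamma(-s)$ and the segment
$\gamma([r-s,\frac\pi2])$, gives $\cos d(s)<0.012$. Hence,
$$
1.55<d(s)\le\pi/2 .
$$
For any minimal geodesic $P$ as in the previous subsection,
\eqref{Hinge} and~\eqref{Shell} imply
$$
0.0084>\cos d(s)\sin s-a_i\sin d(s)\cos s,\qquad i=1,2 .
$$
Since $\cos d(s)\ge0$, $\sin d(s)>0.999$, and $\cos s>0.548$, it follows that
\begin{equation}
\label{Slope}
a_1+a_2>-0.031 .
\end{equation}

Now let
$$
\psi(s)=-0.275\,(s-0.93)^2,
$$
and let $s$ be a point where $d-\psi$ attains its minimum on $[r/2,0.99]$.
Choose a minimal geodesic $P$ for this value of~$s$. For every admissible
variation of~$P$,
\begin{equation}
\label{Barrier}
\ell(\tau)-\ell(0)\ge\psi(s+\tau\sin s)-\psi(s)
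\end{equation}
as long as $s+\tau\sin s$ stays in the interval.

The point $s$ is not the left endpoint, because by~\eqref{Numbers}
$$
(d-\psi)(r/2)>r+0.0059>\pi/2\ge(d-\psi)(0.93).
$$
It is not the right endpoint either. There \eqref{Barrier} with $\tau\le0$
would give $a_1+a_2\le\psi'(0.99)=-0.033$, contrary to~\eqref{Slope}.
So $s$ is an interior point, and~\eqref{Barrier} shows that
$$
b=0.55\,(0.93-s)\sin s\quad\mbox{ and }\quad\ell''(0)\ge-0.55\,(1-c^2)
$$
for all admissible variations. In particular, $b\ge-0.028$,
and Lemma~\ref{Second} yields
\begin{equation}
\label{Final}
0\le\bigl[0.582-2.06\,c^2\bigr]
+\bigl[(3.02\,c-1.02\,c^{-1})\,b+1.4\,c\,|b|\bigr]+4.9\,b^2 .
\end{equation}

If $s\le0.93$, then $0.597\le c\le0.71$ and $0\le b\le0.066$.
The three summands in~\eqref{Final} are then at most $-0.152$, $0.113$,
and $0.022$. If $s\ge0.93$, then $c\ge0.548$ and $-0.028\le b\le0$,
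and they are at most $-0.036$, $0.028$, and $0.004$.
In both cases the sum is negative. This contradiction proves the theorem
and completes the proof of Theorem~\ref{Pinch}.
\qed

\begin{rem}
The parity of the dimension enters Theorem~\ref{Pinch} only through
Klingenberg's estimate. The same proof shows that a closed manifold of any
dimension $n\ge 2$ with $1\le K\le4.03$ and $\inj M\ge\pi/\sqrt{4.03}$
is of rank one type.
\end{rem}

\end{document}
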